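\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}^{3}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\slt}{\mathfrak{sl}}
\newcommand{\cas}{\mathsf{c}}
\newcommand{\f}{\mathsf{f}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sign}{sign}

\title{Chern--Simons Perturbation Theory and Hyperbolic Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
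By constructing propagators which are annihilated by a complex vector field, we determine in every loop order the growth of the perturbative Chern--Simons invariants of closed hyperbolic three-manifolds at the geometric flat connection. Along sequences of manifolds converging to hyperbolic space, with injectivity radius bounded below, the two-loop invariant recovers the volume and all higher invariants are negligible compared to it. For a fixed manifold and the gauge group $SL_{N}$, the two-loop invariant is $-\frac{N^{3}-N}{24}(3\eta+i\vol/\pi^{2})+O(1/N)$. This proves, for closed manifolds, the two-loop case of a conjecture of Gang, Kim and Lee. The same method evaluates the invariants of Seifert manifolds exactly and confirms Witten's prediction, to all orders, at the irreducible connections of Brieskorn spheres.
\end{abstract}

\section{Introduction}
A graph integral in an oriented three-manifold $M$ is specified by a trivalent graph $\Gamma$ and a two-form $\omega$, called a propagator, on the space of pairs of distinct points of $M$. One attaches a copy of $\omega$ to each edge of $\Gamma$ and integrates over the positions of the vertices. If $\omega$ is replaced by the chain of pairs of points which are joined by a gradient line, the integral becomes a count of flow graphs.

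In \cite{Fr}, V. Fromm used flow graphs with a ribbon structure to construct operations parametrized by the homology of moduli spaces of Riemann surfaces. He observed that graphs without external edges can contribute only in dimension at most three. In dimension three such flow graphs are isolated, and one is left with numbers. K. Fukaya had proposed to weight counts of this kind by an acyclic local system (\cite{Fu}), as a Morse theoretic version of the perturbative Chern--Simons invariants of Axelrod--Singer and Kontsevich (\cite{AxSi}, \cite{Ko}). For the trivial local system the two constructions agree (\cite{Wa}, \cite{Sh}) and the invariants have a well-developed theory (\cite{Le}). At an irreducible flat connection, very little is known about their values.

In this paper we relate these values to the geometry of the manifold. Let $\g$ be a complex simple Lie algebra with dual Coxeter number $h$. We normalize the invariant form $\langle\cdot,\cdot\rangle$ so that the Killing form is $2h\langle\cdot,\cdot\rangle$, and put
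\[
\kappa=\frac{h\dim\g}{24}.
\]
For $\slt_{N}$ the form is $\tr(AB)$ and $\kappa=(N^{3}-N)/24$. Let $M$ be closed, connected and oriented. A homomorphism $\rho:\pi_{1}M\to\Aut(\g)$ defines a flat bundle $E$ with fibre $\g$, and $\rho$ is called {\it acyclic} if $H^{*}(M;E)=0$. In this case the sum of the integrals of all connected graphs with $n\geq2$ loops is, after a framing correction for $n=2$, an invariant $S_{n}(M,\rho)\in\C$. The definition is recalled in Section \ref{SecProp}. Witten's theory (\cite{Wi}) predicts that
\begin{equation}\label{EqSeries}
\exp\Big(\sum_{n\geq2}\hbar^{n-1}S_{n}(M,\rho)\Big),\qquad \hbar=\frac{2\pi i}{k+h},
\end{equation}
is the correction to the semiclassical contribution of $\rho$ to the quantum invariant at level $k$.

Suppose now that $M$ is hyperbolic. Fix a homomorphism $\slt_{2}\to\g$ under which $\g$ is a sum of irreducible representations $V_{j}$ of dimension $2j+1$ with integers $j\geq1$. The principal homomorphism has this property for every $\g$. Composing with the holonomy $\pi_{1}M\to PSL_{2}(\C)$, we obtain the {\it geometric connection} $\rho$, which is acyclic. Write $\eta(M)$ for the eta invariant of the signature operator, and $M_{\leq L}$ for the set of points at which the injectivity radius is at most $L$.

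\begin{theorem}\label{ThVol}
For every $n\geq2$ and $\varepsilon>0$ there are $C,\delta>0$ with the following property. Let $M$ be a closed oriented hyperbolic three-manifold of injectivity radius at least $\varepsilon$, and put
\[
s_{2}(M)=-\kappa\Big(3\eta(M)+\frac{i}{\pi^{2}}\vol(M)\Big),\qquad s_{n}(M)=0\quad\text{for }n\geq3.
\]
Then for all $L\geq1$,
\begin{equation}\label{EqMain}
|S_{n}(M,\rho)-s_{n}(M)|\leq C\big(L^{3n}\vol(M_{\leq L})+e^{-\delta L}\vol(M)\big).
\end{equation}
In particular, let $M_{i}$ be a sequence of such manifolds with $\vol((M_{i})_{\leq L})/\vol(M_{i})\to0$ for every $L$. Then
\[
\frac{\operatorname{Im}S_{2}(M_{i},\rho)}{\vol(M_{i})}\longrightarrow-\frac{h\dim\g}{24\pi^{2}},\qquad
\frac{S_{n}(M_{i},\rho)}{\vol(M_{i})}\longrightarrow0\quad\text{for all }n\geq3.
\]
\end{theorem}

The condition on $M_{i}$ is Benjamini--Schramm convergence to $\Hy$. It holds for every tower of normal finite covers whose groups have trivial intersection. Our second result keeps the manifold fixed and lets the gauge group grow.

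\begin{theorem}\label{ThLargeN}
Let $M$ be a closed oriented hyperbolic three-manifold and $\rho_{N}$ the geometric connection for the principal homomorphism $\slt_{2}\to\slt_{N}$. Then, as $N\to\infty$,
\[
S_{2}(M,\rho_{N})=-\frac{N^{3}-N}{24}\Big(3\eta(M)+\frac{i}{\pi^{2}}\vol(M)\Big)+O\Big(\frac1N\Big).
\]
\end{theorem}

For Seifert manifolds there is no error term. Let $M$ be the oriented boundary of the disk bundle of an orbifold line bundle of degree $d\in\mathbb{Q}$ over a closed oriented two-orbifold. Suppose that the disk bundle has isolated singularities $\C^{2}/\mu_{\alpha_{i}}$ with weights $(1,\beta_{i})$. With $s(\beta,\alpha)$ the Dedekind sum, put
\[
\Phi(M)=d-3\sign(d)-12\sum_{i}s(\beta_{i},\alpha_{i}).
\]

\begin{theorem}\label{ThSeifert}
For every $\g$ and every acyclic $\rho$ on such a manifold, $S_{2}(M,\rho)=-\kappa\,\Phi(M)$ and $S_{n}(M,\rho)=0$ for all $n\geq3$.
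\end{theorem}

Corollary \ref{CorWitten} deduces Witten's prediction (\ref{EqSeries}), to all orders, for the irreducible $SU(2)$-connections on the Brieskorn spheres $\Sigma(p_{1},p_{2},p_{3})$.

All three proofs start from one observation. If a nowhere vanishing complex vector field annihilates the propagator, then every graph integrand vanishes pointwise, because it has top degree. Only the framing correction survives. On a Seifert manifold we use the generator of the circle action. On $\Hy$ we use the antiholomorphic parts of the Killing fields, and Section \ref{SubSecH3} constructs an explicit propagator which they annihilate. These fields do not descend to $M$. Moreover, the propagator decays like $e^{-2r}$, which only just balances the volume growth, so that its sum over $\pi_{1}M$ does not converge absolutely. In Section \ref{SubSecProof} we overcome this with a mixing estimate for the frame flow which is uniform in $M$.

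We now compare these results with earlier work. The one-loop term of the theory is the Ray--Singer torsion. Its analogue of Theorem \ref{ThVol} is due to Bergeron--Venkatesh for towers (\cite{BeVe}) and to Abert et al.\ for Benjamini--Schramm convergence (\cite{ABB}). Its analogue of Theorem \ref{ThLargeN} follows from a theorem of M\"uller (\cite{Mu}). Those proofs express the torsion through a spectrum, and no such expression is available for $n\geq2$. On the basis of holography, Gang, Kim and Lee conjectured that $N^{-3}S_{2}$ tends to $\pm i\vol/24\pi^{2}$, up to the framing dependent real part, and that $N^{-3}S_{n}\to0$ for $n\geq3$ (\cite{GKL}). They tested this numerically on knot complements, using state integrals. Theorem \ref{ThLargeN} proves the two-loop statement for the graph integrals of closed manifolds. Theorem \ref{ThVol} establishes the predicted pattern in all loop orders, in the limit of large volume. We do not prove the conjecture for $n\geq3$ and fixed $M$, and we do not compare $S_{n}$ with the state integral series of \cite{DiGa}.

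The quantum invariants of Seifert homology spheres were expanded by Lawrence--Rozansky and Hikami (\cite{LaRo}, \cite{Hi}). Beasley and Witten explained the shape of the answer by a formal localization of the path integral with respect to the circle action (\cite{BeWi}). Theorem \ref{ThSeifert} is a rigorous counterpart of their argument for the graph integrals.

Throughout, $C$ denotes a positive constant whose value may change from line to line. Its allowed dependence is specified in each subsection.

\section{Propagators and Graph Integrals}\label{SecProp}
In this Section we define the invariants $S_{n}$, following \cite{AxSi}, \cite{Ko} and \cite{BoCa}; see also \cite{CaSh}. We will need complex connections on the tangent bundle, and therefore include the proof of invariance.

\subsection{Propagators}
For a finite set $V$, let $M[V]$ be the compactification of the space of injective maps $V\to M$ constructed in \cite{AxSi}. It is a compact manifold with corners, and the maps which forget points are smooth. Its faces of codimension one are indexed by the subsets $S\subset V$ with $|S|\geq2$. The open face of $S$ is a bundle over the configuration space of $V/S$, associated to the frame bundle of $M$. Its fibre is the space $D_{S}$ of injective maps $S\to\R^{3}$ modulo translations and positive dilations.

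In particular, $M[2]$ is the blow-up of $M\times M$ along the diagonal. Its oriented boundary is the sphere bundle $\pi:UM\to M$, on which $v$ denotes the unit vector pointing from the first point to the second. Let $\iota$ exchange the two points as well as the two factors of $E\boxtimes E$. A form is {\it antisymmetric} if $\iota^{*}$ changes its sign. We write $\cas\in\g\otimes\g$ for the Casimir element and $\f(a,b,c)=\langle[a,b],c\rangle$. Both are parallel tensors on $E$.

By a {\it metric connection} we mean a Riemannian metric together with a connection $\nabla$ on $TM\otimes\C$ which preserves the complex bilinear extension of the metric. We write its curvature as $\nabla^{2}=F\times$, so that the Pontryagin form is $p_{1}=\langle F,F\rangle/4\pi^{2}$. The angular form
\begin{equation}\label{EqAngular}
\psi=\psi_{\nabla}=\frac{1}{4\pi}\Big(\frac12\langle v,\nabla v\times\nabla v\rangle-\langle F,v\rangle\Big)\in\Omega^{2}(UM;\C)
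\end{equation}
is closed and is odd under $v\mapsto-v$. We use the same definitions for families over $[0,1]\times M$.

If $\nabla$ is real, then near any point there is an orthonormal frame whose connection form vanishes at that point. Over the point, $\psi$ is then
\begin{equation}\label{EqSynchr}
\frac{1}{4\pi}\big(\mathrm{area}-\langle F,v\rangle\big),
\end{equation}
where $\mathrm{area}$ is the area form of $S^{2}$. Integration over the fibre gives
\begin{equation}\label{EqPush}
\pi_{*}\psi=1,\qquad\pi_{*}\psi^{2}=0,\qquad\pi_{*}\psi^{3}=\tfrac14p_{1}.
\end{equation}
In a fixed real frame these are polynomial identities in the connection form and its derivative. Hence they also hold for complex connections.

\begin{definition}
A propagator for $\nabla$ is a closed antisymmetric form $\omega\in\Omega^{2}(M[2];E\boxtimes E)$ whose restriction to $UM$ is $\psi_{\nabla}\,\cas+\pi^{*}\xi$ for some $\xi\in\Omega^{2}(M;E\otimes E)$. A family of propagators is defined in the same way on $[0,1]\times M[2]$.
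\end{definition}

\begin{lemma}\label{LemmaExist}
Let $\rho$ be acyclic.
\begin{enumerate}
\item The groups $H^{0}(M[2];E\boxtimes E)$ and $H^{1}(M[2];E\boxtimes E)$ vanish, and every metric connection has a propagator.
\item Any two propagators can be joined by a chain of two families.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $H^{*}(M\times M;E\boxtimes E)=0$, the Gysin sequence of the diagonal shows that restriction to $UM$ followed by $\pi_{*}$ is an isomorphism
\begin{equation}\label{EqGysin}
H^{k}(M[2];E\boxtimes E)\xrightarrow{\ \sim\ }H^{k-2}(M;E\otimes E).
\end{equation}
Take a closed form which is mapped to $\cas$. By the Leray--Hirsch theorem, its restriction to $UM$ is cohomologous to a form $\psi\,\cas+\pi^{*}\xi$. We add an exact form to achieve equality and pass to the antisymmetric part. This proves the first claim.

Let $\omega_{0},\omega_{1}$ be propagators for $\nabla_{0},\nabla_{1}$, and join these by a family of metric connections. Its angular form is $\psi_{\nabla_{0}}+d\tau$, where $\tau$ is odd and vanishes at $t=0$. Extend $\tau\cas$ to an antisymmetric one-form $\hat\tau$ on $[0,1]\times M[2]$ which vanishes at $t=0$. The family $\omega_{0}+d\hat\tau$ reduces us to the case $\nabla_{0}=\nabla_{1}$.

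In that case (\ref{EqGysin}) gives $\omega_{1}-\omega_{0}=d\theta$. If $s$ is a section of the trivial bundle $UM$, then $\theta|_{UM}-\pi^{*}s^{*}\theta$ is closed and is annihilated by $s^{*}$. It is therefore exact, as the fibre is simply connected. After changing $\theta$ by an exact form and antisymmetrizing, $\theta|_{UM}$ is pulled back from $M$. Now $\omega_{0}+d(t\theta)$ is the second family.
\end{proof}

\subsection{Graph Integrals in a Manifold}
Let $\Gamma$ be a connected trivalent graph with vertex set $V$. Multiple edges and self-loops are allowed. Choose an order of $V$, an order of the half-edges at each vertex and a direction of each edge. The first two choices order the set of all half-edges. Listing the half-edges edge by edge gives a second order, well defined up to an even permutation. Let $\epsilon$ be the sign of the permutation which relates the two.

For an edge $e$, let $\omega_{e}$ be the pullback of $\omega$ to $M[V]$ by the endpoints of $e$. If $e$ is a self-loop, we take the pullback of $\xi$ instead. Define
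\[
I(\Gamma,\omega)=\epsilon\int_{M[V]}\f^{\otimes V}\Big(\bigwedge_{e}\omega_{e}\Big),\qquad
I_{n}(\omega)=\sum_{\Gamma}\frac{I(\Gamma,\omega)}{|\Aut\Gamma|}.
\]
The integral is independent of the choices. The sum runs over the isomorphism classes of connected trivalent graphs with first Betti number $n$. These have $2n-2$ vertices and $3n-3$ edges, and automorphisms are understood to act on half-edges.

For the framing correction, choose a compact oriented four-manifold $W$ with boundary $M$, and a connection on $TW\otimes\C$ which near the boundary is the sum of $\nabla$ and a trivial connection. By the signature theorem, the number
\[
p(\nabla)=\int_{W}p_{1}-3\sigma(W)
\]
depends only on $\nabla$. For the Levi-Civita connection it equals $3\eta(M)$ (\cite{APS}).

\begin{proposition}\label{PropInv}
The numbers
\begin{equation}\label{EqDefS}
S_{2}(M,\rho)=I_{2}(\omega)-\kappa\,p(\nabla),\qquad S_{n}(M,\rho)=I_{n}(\omega)\quad(n\geq3)
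\end{equation}
are independent of the metric connection and of the propagator.
\end{proposition}

The normalization (\ref{EqDefS}) corresponds to Atiyah's canonical framing. The proof uses the following form of Kontsevich's vanishing lemma, for which we claim no novelty. Up to gauge equivalence in the graph complex it is due to Khoroshkin and Willwacher (\cite{KhWi}, Theorem 7.1). The use of Gaussian parameters is adapted from \cite{BaGa}.

\begin{lemma}\label{LemmaVanish}
Consider a graph without self-loops on a vertex set $S$ with $|S|\geq3$, and let $v_{e}:D_{S}\to S^{2}$ be the direction of the edge $e$. For every $F\in\R^{3}$, the component of top degree of $\bigwedge_{e}v_{e}^{*}(\mathrm{area}-\langle F,v\rangle)$ has integral zero over $D_{S}$.
\end{lemma}
\begin{proof}
If the graph is disconnected, translating one component defines a non-zero vector field on $D_{S}$ which annihilates the integrand. So assume that it is connected, with $b$ edges. After a rotation, $-\langle F,v\rangle=2uv_{3}$ with $u\in\R$. For $x=(z^{1},z^{2},t)\in\R^{3}\setminus0$ and $s>0$ put
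\[
\mathcal{G}(x,s)=\pi^{-3/2}e^{-s^{2}|x|^{2}}\big(d(sz^{1})\wedge d(sz^{2})+u\big)\wedge d(st).
\]
Integrating the $ds$-component over $s$ gives $(\mathrm{area}+2uv_{3})/4\pi$, where $v=x/|x|$. Each of the two summands arises from a positive density in $s$. We may therefore introduce a parameter $s_{e}$ for every edge and apply Fubini's theorem.

Place one vertex at the origin, let $m=|S|-1$, and scale the vector of heights $t$ of the other vertices to lie on the sphere $S^{m-1}$. Up to a constant factor, we must integrate over $\R^{2m}\times S^{m-1}\times\R_{+}^{b}$ the form
\begin{equation}\label{EqTwoFactors}
\Big[\prod_{e}e^{-|w_{e}|^{2}}(dw_{e}^{1}\wedge dw_{e}^{2}+u)\Big]\wedge\Big[\prod_{e}e^{-s_{e}^{2}t_{e}^{2}}d(s_{e}t_{e})\Big].
\end{equation}
Here $(z_{e},t_{e})$ is the difference of the endpoints of $e$ and $w_{e}=s_{e}z_{e}$. We will show that the fibre integral of the first bracket over $\R^{2m}$ is a form of degree zero on $\R_{+}^{b}$. The second bracket has degree $b$, and $S^{m-1}\times\R^{b}_{+}$ has dimension greater than $b$, so this proves the Lemma.

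Let $D:\R^{m}\to\R^{b}$ be the incidence matrix, which is injective, and let $\mathbf{s}$ be the diagonal matrix of the $s_{e}$. The matrix $A=\mathbf{s}D(D^{T}\mathbf{s}^{2}D)^{-1/2}$ satisfies $A^{T}A=1$. We use fibre coordinates $y^{1},y^{2}\in\R^{m}$ with $w^{i}=Ay^{i}$. The first bracket of (\ref{EqTwoFactors}) is $e^{-|y|^{2}}\sum_{k}u^{b-k}\Omega^{k}/k!$, where
\[
\Omega=\sum_{e}dw^{1}_{e}\wedge dw^{2}_{e}=(\vartheta^{1})^{T}\wedge\vartheta^{2}+(y^{1})^{T}Xy^{2},
\]
\[
\vartheta^{i}=dy^{i}+A^{T}dA\,y^{i},\qquad X=dA^{T}(1-AA^{T})\wedge dA.
\]
The fibre integral uses the $m$-th power of the first summand of $\Omega$. What remains is the Gaussian average of $\sum_{k}u^{b-m-k}((y^{1})^{T}Xy^{2})^{k}/k!$. Since $X^{T}=-X$, Wick's formula expresses each term with $k>0$ as a polynomial without constant term in the forms $\tr X^{l}$, $l\geq1$.

Put $\Lambda=\mathbf{s}^{-1}d\mathbf{s}$. Then $(1-AA^{T})dA=(1-AA^{T})\Lambda A$, and $\Lambda\wedge\Lambda=0$ because $\Lambda$ is diagonal. Hence $X=-Y\wedge Y$ with $Y=A^{T}\Lambda A$. The trace of an even power of a matrix of one-forms is zero, so $\tr X^{l}=0$ for all $l\geq1$.
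\end{proof}

\begin{proof}[Proof of Proposition \ref{PropInv}]
By Lemma \ref{LemmaExist} it suffices to consider a family of propagators. Stokes' theorem expresses the change of $I_{n}$ as a sum over graphs $\Gamma$ and faces $S\subset V$. On the face of $S$, an edge between two distinct points of $S$ carries $\psi\,\cas+\xi$, and all other edges carry forms pulled back from the base. Expand the product and integrate the factors $\psi$ over the fibre $D_{S}$.

If $|S|\geq3$, the result is zero. For real connections this follows from (\ref{EqSynchr}) and Lemma \ref{LemmaVanish}. For complex connections it then follows by polynomiality. If $|S|=2$, then by (\ref{EqPush}) only the terms with one or three factors $\psi$ remain.

A term with one factor $\psi$ is the integral of a graph with one four-valent vertex, obtained by contracting the corresponding edge. Any self-loop of this graph carries $\xi$. Each such graph can be expanded into a trivalent graph in three ways. If $a,b,c,d$ are the half-edges at the four-valent vertex, the expansions are related by the cyclic permutations of $b,c,d$. These are even, so the three terms have the same sign. Their tensors add up to
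\[
\langle[a,b],[c,d]\rangle+\langle[a,c],[d,b]\rangle+\langle[a,d],[b,c]\rangle=0.
\]

Three factors $\psi$ occur only for the theta graph, which has twelve automorphisms. In orthonormal coordinates its weight is $-\sum\f_{abc}^{2}=2h\dim\g$. By (\ref{EqPush}), its contribution is $\frac{2h\dim\g}{12}\cdot\frac14\int_{[0,1]\times M}p_{1}$. This is the change of $\kappa\,p(\nabla)$.
\end{proof}

\section{The Invariants}
This Section contains the construction of the propagator on hyperbolic space and the proofs of the three theorems.

\subsection{A Propagator on Hyperbolic Space}\label{SubSecH3}
Let $G=PSL_{2}(\C)$ and $\Hy=G/PSU(2)$, with base point $o$. We identify $T_{o}\Hy$ with the traceless Hermitian matrices, and declare the halves of the Pauli matrices to be a positive orthonormal basis. An oriented hyperbolic manifold is written as $M=\Lambda\backslash\Hy$ with $\Lambda\subset G$. The opposite orientation convention would replace $\rho$ by its complex conjugate.

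The adjoint action identifies $T\Hy\otimes\C$ with $\Hy\times\slt_{2}$. The trivial connection becomes the flat metric connection
\[
\nabla_{Y}Z=\nabla^{LC}_{Y}Z+[Y,Z]=\nabla^{LC}_{Y}Z+i\,Y\times Z,
\]
which descends to $M$. We use this connection until the end of Section \ref{SubSecLargeN}. The next formula is classical (compare \cite{Yo}).

\begin{lemma}\label{LemmaP}
$p(\nabla)=3\eta(M)+i\vol(M)/\pi^{2}$.
\end{lemma}
\begin{proof}
Let $\mathbf{e}$ be the identity of $TM$, viewed as a one-form. The family $\nabla^{LC}+it\,\mathbf{e}\times$ over $[0,1]\times M$ has curvature $\frac12(1-t^{2})\,\mathbf{e}\times\mathbf{e}+i\,dt\wedge\mathbf{e}$. Its Pontryagin form is $\frac{6i}{4\pi^{2}}(1-t^{2})\,dt\wedge d\!\vol$, which has integral $i\vol(M)/\pi^{2}$.
\end{proof}

Let $H=\mathrm{diag}(\frac12,-\frac12)$, and choose the elementary matrices $X_{\pm}$ with $[H,X_{\pm}]=\pm X_{\pm}$ and $[X_{+},X_{-}]=2H$. Put $a_{r}=\exp(rH)$, and let $T=\exp(i\R H)$. We write
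\[
g^{-1}dg=\theta^{0}H+\theta^{+}X_{+}+\theta^{-}X_{-}
\]
with holomorphic one-forms $\theta^{0},\theta^{\pm}$ on $G$. The map
\[
(g,r)\mapsto(x,y)=(ga_{-r/2}\,o,\ ga_{r/2}\,o)
\]
identifies $G/T\times[0,\infty)$ with $\Hy[2]$, and $r$ is the distance between $x$ and $y$. On the boundary, $v=gHg^{-1}$ in the flat trivialization. By (\ref{EqAngular}), $\psi$ is thus a constant multiple of $\theta^{+}\wedge\theta^{-}$. We extend it to $\Hy[2]$ by this formula.

If $G$ acts on a manifold, let $Y_{*}$ be the real vector field generated by $Y\in\slt_{2}$. Consider the complex vector field
\[
\overline{Y}=\tfrac12\big(Y_{*}+i\,(iY)_{*}\big).
\]
We call a form {\it basic} if its contraction with $\overline{Y}$ vanishes for all $Y$. Basic forms are closed under wedge products, under pullback by equivariant maps and under equivariant fibre integration. For the left action of $G$ on itself, $\overline{Y}$ has type $(0,1)$, so all forms of type $(p,0)$ are basic. For Hermitian $Y$, the value of $\overline{Y}$ at $o\in\Hy$ is $Y/2$. The fields $\overline{Y}$ therefore span $T\Hy\otimes\C$ at every point, which gives the following.

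\begin{lemma}\label{LemmaBasic}
A basic form on $\Hy[V]$ of degree greater than $3|V|-3$ is zero.\qed
\end{lemma}

Decompose $\g$ into irreducible summands $V_{j}$ which are orthogonal for $\langle\cdot,\cdot\rangle$, and identify $V_{j}\otimes V_{j}$ with $\End V_{j}$. Then $\cas$ is the sum of the identity maps. Give $V_{j}$ the $SU(2)$-invariant Hermitian norm for which this identification is an isometry onto the Hilbert--Schmidt norm. The flat bundle $\Hy\times\g$ has the $G$-invariant norm $|w|_{go}=|g^{-1}w|$, which descends to $E$. All norms of forms refer to this norm and to the product metric on $\Hy\times\Hy$. Let $\varpi_{j}\in\End V_{j}$ be the projection onto the line of $H$-weight $-j$ along the other weight spaces.

\begin{proposition}\label{PropK}
For every $0<a\leq1$ there is a closed, antisymmetric, $G$-invariant and basic two-form $K=\sum K_{j}$ on $\Hy[2]$, with $K_{j}$ taking values in $\End V_{j}$, which has the following properties.
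\begin{enumerate}
\item Near the boundary $K=\psi\,\cas$. For $r\geq a$ we have $K_{j}=(2j+1)\,g\varpi_{j}g^{-1}\psi$.
\item With a constant $C$ depending only on $a$,
\[
|K_{j}|\leq Cj\,e^{ja}\,r^{-2}\quad(r\leq a),\qquad|K_{j}|\leq Cj\,e^{-(j+1)r}\quad(r\geq a).
\]
For $r\geq1$, each covariant derivative of $K_{j}$ is $O(e^{-(j+1)r})$.
\item In the frames $ga_{-r/2}$ at $x$ and $ga_{r/2}$ at $y$, we have $K=e^{-2r}K_{\infty}+O(e^{-3r})$ for $r\geq1$. Here $K_{\infty}$ is a constant sum of products of a $\g$-valued one-form at $x$ and a $\g$-valued one-form at $y$, and the factors at $y$ have non-zero weight under $T$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B\in\End V_{j}$ satisfy $[H,B]=B$. Then $gBg^{-1}\theta^{+}$ descends to an invariant form on $G/T$. Using $d\theta^{+}=-\theta^{0}\wedge\theta^{+}$, we find
\[
d\big(gBg^{-1}\theta^{+}\big)=-g[X_{-},B]g^{-1}\,\theta^{+}\wedge\theta^{-}.
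\]
We have $\End V_{j}=V_{0}\oplus\dots\oplus V_{2j}$. On $V_{l}$ with $l\geq1$, the element $X_{-}$ maps weight one onto weight zero and multiplies the norm by $\sqrt{l(l+1)}$. Hence every traceless endomorphism of weight zero has the form $[X_{-},B]$, with $|B|$ at most its norm.

Apply this to $1-(2j+1)\varpi_{j}$. We obtain an invariant basic form $\Theta_{j}$, with coefficient of norm at most $Cj$, such that
\[
d\Theta_{j}=g\big(1-(2j+1)\varpi_{j}\big)g^{-1}\psi.
\]
The involution $\iota$ multiplies $g$ on the right by the Weyl element and transposes endomorphisms. Each of these operations exchanges the highest and lowest weight projections. So the right-hand side is antisymmetric, and we may replace $\Theta_{j}$ by its antisymmetric part. Choose a smooth function $\varphi(r)$ which vanishes near $0$ and equals $1$ for $r\geq a$, and put
\[
K_{j}=\psi\cdot1-d(\varphi\,\Theta_{j}).
\]
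Since $dr$ is basic, this form has the stated symmetries, and the first claim holds.

In the two frames of the third claim, an endomorphism $gAg^{-1}$ is represented by $a_{r/2}Aa_{r/2}$. This has norm at most $e^{jr}|A|$, and for $A=\varpi_{j}$ it equals $e^{-jr}\varpi_{j}$. Taking the Hermitian parts of the Maurer--Cartan forms of the two frames, we see that
\[
\alpha_{x}=e^{r/2}\theta^{+}+e^{-r/2}\overline{\theta^{-}},\qquad
\alpha_{y}=e^{-r/2}\theta^{+}+e^{r/2}\overline{\theta^{-}}
\]
are complex coframes, of constant norm, of the planes normal to the geodesic at $x$ and at $y$. Solving for $\theta^{\pm}$ gives
\[
\theta^{+}=\frac{e^{r/2}\alpha_{x}-e^{-r/2}\alpha_{y}}{2\sinh r},\qquad
\theta^{-}=\frac{e^{r/2}\overline{\alpha}_{y}-e^{-r/2}\overline{\alpha}_{x}}{2\sinh r}.
\]
The bounds on $|K_{j}|$ follow. For $r\geq1$, the direction of the segment from $x$ to $y$ and the parallel transport along it have covariant derivatives bounded independently of $r$. This gives the bounds on the derivatives.

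Finally, $\theta^{+}\wedge\theta^{-}=e^{-r}\alpha_{x}\wedge\overline{\alpha}_{y}+O(e^{-2r})$. Only the summands with $j=1$ contribute to $K_{\infty}$. On such a summand, $\varpi_{1}$ is a multiple of $X_{-}\otimes X_{+}$, so the factor at $y$ is $\overline{\alpha}_{y}X_{+}$. Under $T$, the form $\overline{\alpha}_{y}$ transforms like $\theta^{-}$, and $\theta^{-}X_{-}$ is invariant. Hence $\overline{\alpha}_{y}X_{+}$ has weight $\pm2$.
\end{proof}

\subsection{Proof of Theorem \ref{ThVol}}\label{SubSecProof}
We take $a=1$ in Proposition \ref{PropK}. In this subsection, constants may depend on $\g$, the homomorphism $\slt_{2}\to\g$, $n$ and $\varepsilon$, but not on $M$ or on the parameter $R$ below.

We begin with the mixing estimate. The method, a differential equation obtained from a Casimir operator, is that of Ratner (\cite{Ra}). Let $U$ be the right regular representation of $G$ on $L^{2}(\Lambda\backslash G)$, and let $\|\cdot\|_{H^{1}}$ be the first Sobolev norm defined by the left-invariant vector fields.

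\begin{lemma}\label{LemmaMix}
Let $v,w$ be smooth functions on $\Lambda\backslash G$, and suppose that $v$ has weight $m\neq0$ under $T$. Then for $r\geq0$, with an absolute constant $C$,
\[
|\langle U(a_{r})v,w\rangle|\leq C(1+r)e^{-r}\|v\|_{H^{1}}\|w\|_{H^{1}}.
\]
\end{lemma}
\begin{proof}
The representation is an orthogonal sum of irreducible ones, and the summands are also orthogonal in $H^{1}$. By the Cauchy--Schwarz inequality we may assume that $v$ and $w$ lie in one summand.

Split the left-invariant vector field of $Y\in\slt_{2}$ into its parts $Y'$ and $Y''$ of type $(1,0)$ and $(0,1)$. The adjoint of $Y'$ is $-Y''$. The two Casimir operators
\[
\Omega'=H'^{2}+H'+X_{-}'X_{+}',\qquad\Omega''=H''^{2}+H''+X_{-}''X_{+}''
\]
are central and adjoint to each other. Thus $\Omega'-\Omega''$ acts by a scalar $i\lambda$ with $\lambda\in\R$. We have $H'+H''=H$ and $(H'-H'')v=mv$, and so
\[
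i\lambda v=m(H+1)v+(X_{-}'X_{+}'-X_{-}''X_{+}'')v.
\]
Apply $U(a_{r})$ and pair with $w$. The relation $U(a_{r})X_{-}'=e^{-r}X_{-}'U(a_{r})$, and the same relation for $X_{-}''$, allow us to move one derivative onto $w$. For $\phi(r)=\langle U(a_{r})v,w\rangle$ we obtain
\[
|m(\phi'+\phi)-i\lambda\phi|\leq Ce^{-r}\|v\|_{H^{1}}\|w\|_{H^{1}}.
\]
Since $|m|\geq1$, the derivative of $e^{(1-i\lambda/m)r}\phi(r)$ is bounded by $C\|v\|_{H^{1}}\|w\|_{H^{1}}$. Integration gives the claim.
\end{proof}

We identify a form on $M\times M$ with integrable coefficients in $E\boxtimes E$ with the operator on $\Omega^{*}(M;E)$ of which it is the kernel. The signs are chosen so that the exterior derivative of a kernel, as a current, corresponds to the commutator with $d$, and so that a propagator satisfies $[d,\omega]=1$. We use three norms:
\[
\|A\|_{\infty}=\sup_{x,y}|A(x,y)|,\qquad
\|A\|_{1}=\sup_{x}\int|A(x,y)|\,dy+\sup_{y}\int|A(x,y)|\,dx,
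\]
and the operator norm $\|A\|_{2}$ on $L^{2}$. By Schur's test, $\|A\|_{2}\leq C\|A\|_{1}$.

A $G$-invariant kernel on $\Hy$ which vanishes for large $r$ defines a kernel on $M$, by summing over all geodesic segments from $x$ to $y$. This operation respects composition. Fix a smooth function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For $R\geq1$ put
\[
K_{R}=\chi(r-R)\,K,\qquad Q=1-[d,K_{R}].
\]
The kernel of $Q$ is $\pm\chi'(r-R)\,dr\wedge K$. It is smooth, and $Q$ commutes with $d$. On $\Hy$, both $K_{R}$ and $Q$ are basic. We use the same letters for the kernels on $M$.

\begin{lemma}\label{LemmaQ}
On $M$ we have $\|K_{R}\|_{1}\leq CR$, $\ \|Q\|_{1}+\|Q\|_{\infty}\leq C$ and $\|Q^{3}\|_{2}\leq CRe^{-R}$.
\end{lemma}
\begin{proof}
The sphere of radius $r$ has area $4\pi\sinh^{2}r$. The number of geodesic segments of length at most $r$ between two points of $M$ is at most $Ce^{2r}$, because the injectivity radius is at least $\varepsilon$. The first two bounds now follow from Proposition \ref{PropK}. The first covariant derivatives of $Q$ in either variable satisfy the same bound in $\|\cdot\|_{1}$. Hence $Q$ and its transpose $Q^{t}$ map $L^{2}$ to $H^{1}$ with norm at most $C$.

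Let $\alpha,\beta\in\Omega^{*}(M;E)$, and let $\tilde\alpha,\tilde\beta$ be their lifts to vector-valued functions on the frame bundle $\Lambda\backslash G$. Parametrize geodesic segments by their length and by a frame at the initial point. Then
\[
\int_{M}\langle\beta\wedge Q\alpha\rangle=\int_{R}^{R+1}\sinh^{2}r\int_{\Lambda\backslash G}q_{r}\big(\tilde\beta(g),\tilde\alpha(ga_{r})\big)\,dg\,dr,
\]
where $q_{r}$ is a bilinear form on a fixed finite-dimensional space. By the third part of Proposition \ref{PropK},
\[
q_{r}=\chi'(r-R)\big(e^{-2r}q+O(e^{-3r})\big).
\]
The form $dr$ has weight zero. So $q$ involves only components of $\tilde\alpha$ which have non-zero weight under $T$. We apply Lemma \ref{LemmaMix} to $q$ and the Cauchy--Schwarz inequality to the error term, and obtain
\[
\Big|\int_{M}\langle\beta\wedge Q\alpha\rangle\Big|\leq CRe^{-R}\|\alpha\|_{H^{1}}\|\beta\|_{H^{1}}.
\]
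Replacing $\alpha$ by $Q\alpha$ and $\beta$ by $Q^{t}\beta$ gives the last bound.
\end{proof}

From now on $R\geq R_{0}$, where $R_{0}$ is a large constant. Let $T_{m}$ be the antisymmetric part of the kernel of $K_{R}Q^{m}$. Thus $T_{0}=K_{R}$. For $m\geq1$ the kernel $T_{m}$ is smooth on $M\times M$, because $K_{R}$ acts by fibre integration along $M[2]\to M$. Lemma \ref{LemmaQ} gives
\begin{align}
\|T_{m}\|_{1}+\|T_{m}\|_{\infty}&\leq RC^{m}&&(m\geq1),\label{EqCrude}\\
\|T_{m}\|_{2}+\|T_{m}\|_{\infty}&\leq CRe^{-mR/8}&&(m\geq5).\label{EqSmall}
\end{align}
To see (\ref{EqSmall}), note that $Q(x,\cdot)$ and $Q(\cdot,y)$ have $L^{2}$-norm at most $C$. Therefore $\|Q^{m}\|_{\infty}\leq C\|Q^{m-2}\|_{2}$. Now use that $\|Q^{3}\|_{2}\leq e^{-7R/8}$ and that $\lfloor(m-2)/3\rfloor\geq m/7$ for $m\geq5$.

Applied to the derivatives of the outer factors, the same argument shows that $\sum_{m\geq1}K_{R}Q^{m}$ converges in $C^{\infty}(M\times M)$. We have $[d,K_{R}(1-Q)^{-1}]=1$, which incidentally shows that $\rho$ is acyclic. It follows that
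\begin{equation}\label{EqOmega}
\omega=\sum_{m\geq0}T_{m}
\end{equation}
is a propagator for $\nabla$.

Let $b=3n-3$ be the number of edges. Write $T_{0}=K^{s}+K^{b}$, where $K^{s}$ is $K$ multiplied by a fixed cutoff function of $r$, equal to $1$ near $0$ and supported in $r<\min(1,\varepsilon)/b$. The kernel $K^{b}$ is smooth on $M\times M$ and satisfies $\|K^{b}\|_{1}+\|K^{b}\|_{\infty}\leq CR$. The form $\xi$ of the propagator (\ref{EqOmega}) is the restriction of $K^{b}+\sum_{m\geq1}T_{m}$ to the diagonal.

\begin{lemma}\label{LemmaTree}
Consider a connected graph with at most $b$ edges. Let each edge carry either $K^{s}$ or a smooth kernel $A$ with $\|A\|_{1}+\|A\|_{\infty}\leq B$, where $B\geq1$; self-loops carry smooth kernels. Fix the position of one vertex. Then the pointwise norm of the wedge product of all these forms has integral at most $CB^{b}$ over the positions of the other vertices.
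\end{lemma}
\begin{proof}
Call the components of the subgraph formed by all vertices and the edges carrying $K^{s}$ clusters. On the support of the integrand, a cluster $S$ lies in an embedded ball. The wedge product of its forms is smooth on $\Hy[S]$ and has compact support once one of its points is fixed. Each coefficient of this product, times the volume form, is obtained by wedging with coframe elements pulled back from $\Hy$. It is thus a smooth form of top degree on $\Hy[S]$. By homogeneity, the norm of the product has integral at most $C$ when any one point of $S$ is fixed.

Choose a spanning tree in the graph obtained by contracting the clusters, rooted at the fixed vertex. Bound the smooth kernels outside the tree by $\|\cdot\|_{\infty}$. Then integrate from the leaves towards the root, using the preceding bound for the clusters and $\|\cdot\|_{1}$ for the edges of the tree.
\end{proof}

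We can now estimate $I(\Gamma,\omega)$. Inserting (\ref{EqOmega}) writes it as a sum over all assignments of integers $m_{e}\geq0$ to the edges. Put $m=\max m_{e}$.

{\it Terms with $m\leq4$.} Each $T_{m_{e}}$ comes from a basic kernel on $\Hy$ which is supported in $r\leq5(R+1)$. The integrand is therefore a sum over the choices of a geodesic segment of at most this length for every edge. Put $L=5b(R+1)$, and suppose that the injectivity radius at the first vertex exceeds $L$. Then all the segments lie in an embedded ball around that vertex. Lifting to $\Hy$, the integrand becomes a basic form of top degree, and it vanishes by Lemma \ref{LemmaBasic}. So we only have to integrate over the configurations whose first vertex lies in $M_{\leq L}$. By Lemma \ref{LemmaTree} and (\ref{EqCrude}), these terms contribute at most
\begin{equation}\label{EqNear}
CR^{b}\vol(M_{\leq L}).
\end{equation}

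{\it Terms with $m\geq5$.} Choose an edge $e$ with $m_{e}=m$, and put $B=RC^{m}$. If $\Gamma\setminus e$ is connected, we bound $T_{m}$ on $e$ by $\|T_{m}\|_{\infty}$ and apply Lemma \ref{LemmaTree} to the rest of the graph.

If $e$ separates $\Gamma$, we integrate over all vertices except its two endpoints. The two components give $E$-valued forms $\alpha$ and $\beta$ on $M$. By Lemma \ref{LemmaTree}, the product of their supremum norms is at most $CB^{2b}$. The term is $\pm\int_{M}\langle\beta\wedge T_{m}\alpha\rangle$, which is bounded by $CB^{2b}\|T_{m}\|_{2}\vol(M)$.

In both cases (\ref{EqSmall}) applies. There are at most $(m+1)^{b}$ assignments with maximum $m$. If $R_{0}$ is large enough, these terms therefore contribute at most
\begin{equation}\label{EqFar}
C\vol(M)\sum_{m\geq5}(m+1)^{b}(RC^{m})^{2b}Re^{-mR/8}\leq Ce^{-R/2}\vol(M).
\end{equation}

By (\ref{EqDefS}) and Lemma \ref{LemmaP}, we have $S_{n}(M,\rho)-s_{n}(M)=I_{n}(\omega)$. Thus (\ref{EqNear}) and (\ref{EqFar}) prove (\ref{EqMain}) for $L\geq5b(R_{0}+1)$, with $\delta=1/(10b)$. The choice $R=R_{0}$ shows that $|S_{n}-s_{n}|\leq C\vol(M)$, which covers the smaller values of $L$. For the last statement of the Theorem, divide by $\vol(M_{i})$, let $i\to\infty$ and then let $L\to\infty$. Since $\eta(M_{i})$ is real, it does not affect the imaginary part. This completes the proof of Theorem \ref{ThVol}.\qed

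\subsection{The Large $N$ Limit}\label{SubSecLargeN}
We now prove Theorem \ref{ThLargeN}. Constants may depend on $M$, but not on $N$ or $j$.

Choose the principal homomorphism so that $SU(2)$ acts unitarily on $\C^{N}$. Then $\slt_{N}=V_{1}\oplus\dots\oplus V_{N-1}$, and the norm fixed in Section \ref{SubSecH3} is the Hilbert--Schmidt norm. As a representation with a bilinear form and a norm, $V_{j}$ does not depend on $N$. The dependence on $N$ is contained in the tensor $\f$.

\begin{lemma}\label{LemmaF}
Let $A_{i}\in V_{j_{i}}$ be unit vectors. Then $|\f(A_{1},A_{2},A_{3})|\leq2\sqrt{(2j_{1}+1)/N}$, and the left-hand side is zero unless $j_{1},j_{2},j_{3}$ satisfy the triangle inequalities.
\end{lemma}
\begin{proof}
Extend $A_{1}$ to an orthonormal basis $B_{l}$ of $V_{j_{1}}$. The matrix $\sum_{l}B_{l}B_{l}^{*}$ commutes with $SU(2)$ and has trace $2j_{1}+1$. By Schur's lemma it is the scalar $(2j_{1}+1)/N$. Hence $A_{1}$ has operator norm at most $\sqrt{(2j_{1}+1)/N}$, which gives the bound. The second claim is the Clebsch--Gordan rule.
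\end{proof}

Apply Proposition \ref{PropK} with $3a$ smaller than both $1$ and the injectivity radius of $M$. For $j\geq2$, the sum of $K_{j}$ over all geodesic segments converges with all derivatives. It is a propagator $\omega_{j}$ for the flat bundle with fibre $V_{j}$. For $j=1$ we take the propagator (\ref{EqOmega}) with $\g=\slt_{2}$. The forms $\omega_{j}$ do not depend on $N$, and $\omega=\omega_{1}+\dots+\omega_{N-1}$ is a propagator for $\rho_{N}$.

Let $K_{j}^{s}$ be $K_{j}$ multiplied by a fixed cutoff function of $r$ which equals $1$ on $[0,2a]$ and vanishes on $[3a,\infty)$. Then $U_{j}=\omega_{j}-K_{j}^{s}$ is smooth on $M\times M$. For $j\geq2$ it is a sum over segments of length at least $2a$, and the sum of $e^{-3r}$ over all segments between two points is bounded. Proposition \ref{PropK} therefore gives
\begin{equation}\label{EqSpin}
\|U_{j}\|_{\infty}\leq Cj\,e^{-2aj},\qquad\|K^{s}_{j}\|_{1}\leq Cj\,e^{aj}.
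\end{equation}
After enlarging $C$, this holds for $j=1$ as well.

There are two graphs with $n=2$, the theta graph and the dumbbell. Expand their integrals by assigning to each edge one of the forms $K^{s}_{j}$ or $U_{j}$. In the theta graph, a product of two forms $K^{s}$ lifts to a basic four-form on $\Hy[2]$, and it vanishes by Lemma \ref{LemmaBasic}. In the dumbbell, the two self-loops carry forms $U$.

So in every non-zero term, two edges carry forms $U_{j_{1}}$ and $U_{j_{2}}$. By the triangle inequalities, the index of the third edge satisfies $j_{3}\leq j_{1}+j_{2}$ for both graphs. By (\ref{EqSpin}) and Lemma \ref{LemmaF}, applied at both vertices, the term is at most
\[
\frac{C}{N}\,(j_{1}+j_{2})^{c}\,e^{aj_{3}-2a(j_{1}+j_{2})}\leq\frac{C}{N}\,(j_{1}+j_{2})^{c}\,e^{-a(j_{1}+j_{2})},
\]
where $c$ is an absolute constant. Summing over $j_{1},j_{2}$ and $j_{3}\leq j_{1}+j_{2}$ gives $I_{2}(\omega)=O(1/N)$. Theorem \ref{ThLargeN} now follows from (\ref{EqDefS}) and Lemma \ref{LemmaP}.\qed

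\subsection{Seifert Manifolds}
Let $M$ be as in Theorem \ref{ThSeifert}, and let $X$ be the generator of its circle action. It vanishes nowhere. We also write $X$ for the induced vector fields on the spaces $M[V]$. Choose an invariant metric in which $X$ has unit length, and let $\lambda$ be the dual one-form. The bundle $\ker\lambda$ is the pullback of the tangent bundle of the base orbifold. Let $\nabla$ be the sum of the pulled back Levi-Civita connection and the connection for which $X$ is parallel. The circle acts on $TM$ by parallel transport and $i_{X}F=0$. By (\ref{EqAngular}), $\psi$ is invariant and $i_{X}\psi=0$.

\begin{lemma}\label{LemmaCircle}
If $\rho$ is acyclic, there is a propagator $\omega$ for $\nabla$ with $i_{X}\omega=0$.
\end{lemma}
\begin{proof}
The class $z$ of a regular orbit is central in $\pi_{1}M$. So the Lie algebra of the Zariski closure of the group generated by $\rho(z)$ consists of invariant elements of $\g$. As $H^{0}(M;E)=0$, the automorphism $\rho(z)$ has finite order. Parallel transport along the orbits thus defines an action of a finite cover of the circle on $E$. By averaging we find an invariant propagator $\omega_{0}$, with boundary value $\psi\,\cas+\pi^{*}\xi_{0}$.

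The one-form $i_{X}\omega_{0}$ is closed. By Lemma \ref{LemmaExist} it equals $du$ for a unique section $u$, which is therefore invariant and antisymmetric. On $UM$ we have $du=\pi^{*}i_{X}\xi_{0}$, so the restriction of $u$ is pulled back from $M$. Let $\hat\lambda$ be the mean of the pullbacks of $\lambda$ under the two projections $M[2]\to M$. Then $\omega=\omega_{0}+d(u\hat\lambda)$ is a propagator for $\nabla$, and Cartan's formula gives $i_{X}\omega=du-du=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThSeifert}]
For the propagator of Lemma \ref{LemmaCircle} we also have $i_{X}\xi=0$. Every graph integrand has top degree and is annihilated by $X$, so it vanishes. It remains to show that $p(\nabla)=\Phi(M)$.

Let $W$ be the orbifold disk bundle, which has signature $\sign(d)$. Its tangent bundle is the sum of a horizontal and a vertical line bundle. On the first we use the connection pulled back from the base, whose Chern form has square zero. On the second we use a connection for which the radial unit vector is parallel near the boundary. Its Chern form represents the Thom class, so the square has integral $d$. Hence $\int_{W}p_{1}=d$.

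For a closed oriented four-orbifold $Z$ with isolated singularities $\C^{2}/\mu_{\alpha_{i}}$ of weights $(1,\beta_{i})$, the signature theorem of \cite{Ka} reads
\[
\sigma(Z)=\frac13\int_{Z}p_{1}-4\sum_{i}s(\beta_{i},\alpha_{i}).
\]
Apply it to the union of $W$ with the reverse of a smooth manifold bounded by $M$. This gives $p(\nabla)=d-3\sign(d)-12\sum_{i}s(\beta_{i},\alpha_{i})$.
\end{proof}

Finally, let $p_{1},p_{2},p_{3}\geq2$ be pairwise coprime integers with product $P$. Let $\Sigma$ be the Brieskorn sphere $\Sigma(p_{1},p_{2},p_{3})$, oriented as the link of a singularity. Here $d=-1/P$, $\alpha_{i}=p_{i}$ and $\beta_{i}P/p_{i}\equiv-1\pmod{p_{i}}$. Therefore
\[
\Phi(\Sigma)=3-\frac1P+12\sum_{i}s(P/p_{i},p_{i}).
\]
There are finitely many irreducible flat $SU(2)$-connections on $\Sigma$, and all of them are acyclic (\cite{FiSt}).

Let $Z_{k}$ be the Witten--Reshetikhin--Turaev invariant for $SU(2)$, normalized by $Z_{k}(S^{2}\times S^{1})=1$, and put $\hbar=2\pi i/(k+2)$. By \cite{LaRo} and \cite{Hi}, there is an asymptotic expansion
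\begin{equation}\label{EqLR}
Z_{k}(\Sigma)\sim e^{-\hbar\Phi(\Sigma)/4}\sum_{\rho}a_{\rho}\,e^{2\pi i(k+2)\,\mathrm{cs}(\rho)}+(k+2)^{-1/2}\,W(\hbar).
\end{equation}
The sum runs over the irreducible connections, and $\mathrm{cs}(\rho)$ is the Chern--Simons invariant. The constants $a_{\rho}$ do not depend on $k$, and the power series $W$ belongs to the trivial connection. Since $\kappa=1/4$ for $\slt_{2}$, Theorem \ref{ThSeifert} identifies the factor in front of the sum.

\begin{corollary}\label{CorWitten}
The contribution of every irreducible connection $\rho$ to the expansion (\ref{EqLR}) is
\[
a_{\rho}\,e^{2\pi i(k+2)\,\mathrm{cs}(\rho)}\exp\Big(\sum_{n\geq2}\hbar^{n-1}S_{n}(\Sigma,\rho)\Big).
\]
\end{corollary}

For example, both irreducible connections on the Poincar\'e sphere have $S_{2}=-181/120$ and $S_{n}=0$ for all $n\geq3$.

\end{document}
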